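# Fractional $p$-caloric functions for all $p>2$: Lipschitz continuity in time and the sharp Hölder exponent in space

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $p>2$ and $s\in(0,1)$, we prove that local weak solutions of $\partial_tu+(-\Delta_p)^su=0$ are Lipschitz in time and of class $C^{0,\gamma}$ in space, where $\gamma=\min\{1,sp/(p-2)\}$. No continuity of the tail is assumed. When $\gamma<1$, the exponent cannot be improved. Thus spatial Lipschitz regularity holds exactly when $p\le 2/(1-s)$. In contrast, stationary solutions are locally Lipschitz for all $p>2$ and $s\in(0,1)$, and they are $C^{1,\alpha}$ when $p>2/(1-s)$.

## 1. Introduction

Throughout, $d\ge1$, $p>2$, $s\in(0,1)$, and
$$\sigma=sp,\qquad J(a)=|a|^{p-2}a,\qquad k(z)=|z|^{-d-\sigma},\qquad \gamma=\min\Big\{1,\frac{\sigma}{p-2}\Big\}.$$
In double integrals we write $\delta v=v(x)-v(y)$. The space $L^{p-1}_\sigma$ consists of the functions $v$ with $\int_{\mathbb R^d}|v|^{p-1}(1+|y|)^{-d-\sigma}dy<\infty$, and
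$$\operatorname{Tail}(v;R)=\Big(R^\sigma\int_{|y|>R}|v(y)|^{p-1}k(y)\,dy\Big)^{1/(p-1)}.$$

A *weak solution* of
$$\partial_tu+(-\Delta_p)^su=0\tag{1.1}$$
in $\Omega\times I$ is a function
$$u\in C_{\rm loc}(I;L^2_{\rm loc}(\Omega))\cap L^p_{\rm loc}(I;W^{s,p}_{\rm loc}(\Omega))\cap L^\infty_{\rm loc}(I;L^{p-1}_\sigma)$$
such that
$$-\iint u\,\partial_t\varphi\,dx\,dt+\frac12\int\!\!\iint J(\delta u)\,\delta\varphi\;k(x-y)\,dx\,dy\,dt=0\qquad\text{for all }\varphi\in C_c^\infty(\Omega\times I).$$
Weak solutions are locally bounded [S, DZZ] and have a continuous representative in $\Omega\times I$ [L, Theorem 1.1]. These are the only regularity results we use.

### Previous results

* Brasco, Lindgren and Strömqvist [BLS] proved Hölder continuity in space with every exponent below $\min\{1,\sigma/(p-1)\}$. In time they obtained every exponent below $1$ if $\sigma\le p-1$, and every exponent below $1/(\sigma-p+2)$ otherwise.
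* Jesus, Sobral and Urbano [JSU, Theorem 1.1] assumed $\sigma>p-2$, that is $p<2/(1-s)$, and the tail continuity $u\in C_{\rm loc}(I;L^{p-1}_\sigma)$. They proved Lipschitz continuity in space. In time they obtained Lipschitz continuity for $p-2<\sigma<p-1$, and the exponents of [BLS] for $\sigma\ge p-1$.
* Prasad [P] independently proved spatial Lipschitz continuity for $\sigma>p-1$. His result allows bounded tails, more general kernels, and all $p>1$.
* Under the hypotheses of [JSU], Giovagnoli, Jesus and Silvestre [GJS2] proved $\nabla u\in C^{\alpha_0}_{\rm loc}$ for some non-explicit $\alpha_0=\alpha_0(d,s,p)>0$. They deduced that $u$ is $C^1$ in time if $\sigma<p-1+\alpha_0$ and log-Lipschitz in time in the case of equality. For $\sigma>p-1+\alpha_0$ their time exponent is $(1+\alpha_0)/(\sigma-p+2)<1$.

For the stationary equation, every Hölder exponent below $\gamma$ was obtained in [BDLMS]. Lipschitz continuity was proved by Biswas and Topp [BT] and Biswas and Sen [BS], and $C^{1,\alpha}$ regularity in [GJS1]. For $p>2$, these Lipschitz and $C^{1,\alpha}$ results require $\sigma>p-2$.

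### New results

**Theorem 1.** *Let $p>2$ and $s\in(0,1)$. Let $u$ be a weak solution of (1.1) in $B_{2R}\times(-2T,0)$ with*
$$M:=\sup_{B_{2R}\times(-2T,0)}|u|+\operatorname*{ess\,sup}_{-2T<t<0}\operatorname{Tail}(u(\cdot,t);2R)+\Big(\frac{R^\sigma}{T}\Big)^{\frac1{p-2}}<\infty .$$
*Then, for all $(x,t),(y,\tau)\in B_R\times(-T,0)$,*
$$|u(x,t)-u(y,\tau)|\le C(d,s,p)\,M\left[\Big(\frac{|x-y|}{R}\Big)^{\gamma}+\frac{M^{p-2}|t-\tau|}{R^\sigma}\right].$$

The quantity $M$ is finite on every compactly contained cylinder. Hence every weak solution has $\partial_tu\in L^\infty_{\rm loc}$. The last term of $M$ is the scale-invariant form of the additive constant $1$ in the estimates of [P, GJS2].

**Theorem 2.** *Let $\sigma<p-2$. There are $T>0$ and a weak solution $u\in C([-T,T];C_b(\mathbb R^d))$ of (1.1) in $\mathbb R^d\times(-T,T)$ such that, for every $t$ and every $\gamma'>\gamma$, the function $u(\cdot,t)$ is not $C^{0,\gamma'}$ in any neighbourhood of the origin.*

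**Theorem 3.** *Let $p>2$ and $s\in(0,1)$. Let $u\in W^{s,p}_{\rm loc}(\Omega)\cap L^{p-1}_\sigma$ be a weak solution of $(-\Delta_p)^su=0$ in $\Omega$.*

*(a) $u$ is locally Lipschitz in $\Omega$. If $u$ is bounded and $B_{2R}\subset\Omega$, then $\|\nabla u\|_{L^\infty(B_R)}\le C(d,s,p)R^{-1}\|u\|_{L^\infty(\mathbb R^d)}$.*

*(b) If $\sigma<p-2$, then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ for every $\alpha<\min\{1,p-2-\sigma\}$.*

These theorems go beyond the results above in four ways.

1. **Time regularity.** Lipschitz continuity in time holds for all $p>2$ and all $s$. Even for continuous tails, this is new when $\sigma\ge p-1+\alpha_0$ and when $\sigma\le p-2$. In our class it cannot be improved to $C^1$, by [BLS, Remark 1.3].
2. **Space regularity.** The remaining range $\sigma\le p-2$ is settled. The exponent rises from "anything below $\sigma/(p-1)$" to exactly $\sigma/(p-2)$. This gives Lipschitz continuity at the endpoint $p=2/(1-s)$, and the exponent is sharp beyond the endpoint.
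3. **Tails.** Tail continuity is not needed for any choice of parameters.
4. **The stationary equation.** The restriction $p<2/(1-s)$ is removed from the Lipschitz theorem, and $C^{1,\alpha}$ regularity is extended to $p>2/(1-s)$.

We do not reprove the gradient estimates of [GJS1, GJS2] for $\sigma>p-2$, and we do not treat stationary $C^{1,\alpha}$ regularity at $\sigma=p-2$.

### Method

In space we double the variables, following Ishii and Lions [IL]. When $\sigma\ge p-1$ we also use the cone of concavity of [BCI, BT]. The new step is to cut the kernel at a stopping radius determined by the solution. Beyond this radius we move the translation onto the kernel, as is done for the tail in [BDLMS, GJS1]. The choice of radius makes the resulting term coercive, so no bootstrap is needed.

In time we use the homogeneity of the equation, as Bénilan and Crandall [BC] did for semigroups. Their comparison argument is not available for local solutions. We replace it by an $L^\infty$ estimate for linear equations whose kernels have *no lower bound* (Lemma 4.2). Its proof is a De Giorgi iteration with time-dependent levels. Such levels were used to absorb tails by Kassmann and Weidner [KW]. For the local $p$-Laplacian, boundedness of $\partial_tu$ was proved by a Bernstein argument in [LLYZ].

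## 2. Preliminaries

Unless stated otherwise, $c$ and $C$ are positive constants that depend only on $d,s,p$. We call such constants universal. We use the elementary inequalities
$$J(b)-J(b-D)\ge c_pD(|b|+D)^{p-2}\quad(D\ge0),\qquad |J(a)-J(b)|\le (p-1)\max\{|a|,|b|\}^{p-2}|a-b|.\tag{2.1}$$

We call $u$ *normalized* if it is a continuous weak solution in a neighbourhood of $\overline B_{12}\times[0,1]$, if $|u|\le1$ on $\overline B_{12}\times[0,1]$, and if
$$\int_{\mathbb R^d}|u(y,t)|^{p-1}(1+|y|)^{-d-\sigma}dy\le1\qquad\text{for a.e. }t\in(0,1).$$

Split $k=k_0+k_\infty$, where $k_0=(k-1)_+$ is supported in $\overline B_1$ and $k_\infty=\min\{k,1\}$. A normalized solution satisfies
$$\partial_tu=\mathcal Au+f\quad\text{in }B_{11}\times(0,1),\qquad \langle\mathcal Av,\varphi\rangle:=-\frac12\iint J(\delta v)\,\delta\varphi\;k_0(x-y)\,dx\,dy,\tag{2.2}$$
where
$$f(x,t)=F(x,t,u(x,t)),\qquad F(x,t,a)=\int J(u(y,t)-a)\,k_\infty(x-y)\,dy .$$
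We have $|\nabla k_\infty|\le Ck_\infty$, and $k_\infty(x-y)\le C(1+|y|)^{-d-\sigma}$ for $x\in B_{11}$. Hence $F$ is bounded and Lipschitz in $(x,a)\in B_{11}\times[-1,1]$, with universal constants. It is also nonincreasing in $a$. Therefore, for a.e. $t$ and all $x,y\in B_{11}$,
$$|f(x,t)|\le C,\qquad|f(x,t)-f(y,t)|\le C\big(|x-y|+|u(x,t)-u(y,t)|\big),\tag{2.3}$$
$$f(x,t)-f(y,t)\le C|x-y|\qquad\text{if }u(x,t)\ge u(y,t).\tag{2.4}$$

We use the following standard chain rule. It is proved by mollification in time and holds for any $s\in(0,1)$ and $p\ge2$. Let $B$ be a ball and $\eta\in C_c^\infty(B)$. Let $w\in C(\overline B\times[t_1,t_2])\cap L^p(t_1,t_2;W^{s,p}(B))$ satisfy $\partial_tw\in L^{p'}(t_1,t_2;W_0^{s,p}(B)^*)$. Then
$$\frac12\int\eta^2w_+^2\,dx\,\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\langle\partial_tw,\eta^2w_+\rangle\,dt,\tag{2.5}$$
and the same holds with $w$ in place of $w_+$.

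The next lemma replaces the viscosity theory. It requires no continuity of $f$ in time.

**Lemma 2.1.** *Let $u$ be normalized, $X,Y\in B_9$ and $t_0\in(0,1]$. Let $\phi$ be smooth near $(X,Y,t_0)$. Suppose that $u(x,t)-u(y,t)\le\phi(x,y,t)$ near $(X,Y,t_0)$ for $t\le t_0$, with equality at $(X,Y,t_0)$. Put*
$$a(z)=u(X+z,t_0)-u(X,t_0),\qquad b(z)=u(Y+z,t_0)-u(Y,t_0).$$
*Then*
$$\partial_t\phi(X,Y,t_0)\le\liminf_{\kappa\downarrow0}\int_{|z|>\kappa}\big(J(a)-J(b)\big)k_0\,dz+\limsup_{t_1\uparrow t_0}\frac1{t_0-t_1}\int_{t_1}^{t_0}\big(f(X,t)-f(Y,t)\big)dt .$$

*Proof.* Constants $C_\phi$ may depend on $\phi$. By Taylor's formula there are quadratic polynomials $\varphi_1,\varphi_2$ with $\varphi_1(X)=u(X,t_0)$, $\varphi_2(Y)=u(Y,t_0)$ and
$$\phi(x,y,t_0)\le\varphi_1(x)-\varphi_2(y)-|x-X|^2-|y-Y|^2$$
near $(X,Y)$. Taking $y=Y$, and then $x=X$, gives
$$u(x,t_0)\le\varphi_1(x)-|x-X|^2,\qquad u(y,t_0)\ge\varphi_2(y)+|y-Y|^2.\tag{2.6}$$
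Fix small $\kappa,\varepsilon>0$ and set
$$P(t)=\max_{\overline B_{2\kappa}(X)}\big(u(\cdot,t)-\varphi_1\big),\qquad Q(t)=\max_{\overline B_{2\kappa}(Y)}\big(\varphi_2-u(\cdot,t)\big).$$
These functions are continuous and vanish at $t_0$. For $t_1<t_0$ close to $t_0$,
$$P(t_1)+Q(t_1)\le\max_{x,y}\big[\phi(x,y,t_1)-\phi(x,y,t_0)\big]\le-(t_0-t_1)\big(\partial_t\phi(X,Y,t_0)-C_\phi\kappa\big).\tag{2.7}$$

The function $I_\kappa(x,t)=\int_{|z|>\kappa}J(u(x+z,t)-u(x,t))k_0\,dz$ is continuous. Pairing $z$ with $-z$ and using (2.1), we also have
$$\Big|\,\mathrm{P.V.}\!\int_{|z|<\kappa}J(\varphi_i(x+z)-\varphi_i(x))\,k_0\,dz\Big|\le C_\phi\kappa^{p-\sigma}\qquad(x\in B_{10},\ i=1,2).$$
For $t\in[t_1,t_0]$ define
$$g(t)=P(t_1)+\int_{t_1}^t\big(I_\kappa(X,t_0)+C_\phi\kappa^{p-\sigma}+\varepsilon+f(X,\tau)\big)d\tau,\qquad\zeta=(u-\varphi_1-g)_+\mathbf 1_{B_{2\kappa}(X)}.$$
Then $\zeta(\cdot,t_1)=0$. As $t_1\uparrow t_0$ we have $\sup|g|\to0$, so by (2.6) the support of $\zeta$ shrinks to $(X,t_0)$. Take $t_1$ so close to $t_0$ that $\zeta(\cdot,t)$ is supported in $B_{\kappa/2}(X)$ and, using (2.3),
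$$I_\kappa(x,t)+f(x,t)\le I_\kappa(X,t_0)+f(X,t)+\varepsilon\qquad\text{on }\{\zeta>0\},\text{ for a.e. }t.$$

If $|x-y|<\kappa$ and $\delta\zeta\ne0$, then both points lie in $B_{2\kappa}(X)$ and $(J(\delta u)-J(\delta\varphi_1))\,\delta\zeta\ge0$. Hence
$$\langle\mathcal Au,\zeta\rangle\le\int\big(I_\kappa+C_\phi\kappa^{p-\sigma}\big)\zeta\,dx .$$
By (2.2) and (2.5),
$$\frac12\int\zeta(x,t_0)^2dx\le\int_{t_1}^{t_0}\!\!\int\big(I_\kappa+C_\phi\kappa^{p-\sigma}+f-g'\big)\zeta\,dx\,dt\le0 .$$
Thus $\zeta(X,t_0)=0$, which means $g(t_0)\ge0$. In other words,
$$-P(t_1)\le\int_{t_1}^{t_0}\big(I_\kappa(X,t_0)+C_\phi\kappa^{p-\sigma}+\varepsilon+f(X,t)\big)dt .$$
The same argument for $-u$ at $Y$ gives
$$-Q(t_1)\le\int_{t_1}^{t_0}\big(-I_\kappa(Y,t_0)+C_\phi\kappa^{p-\sigma}+\varepsilon-f(Y,t)\big)dt .$$
Add these inequalities, use (2.7), and divide by $t_0-t_1$. Then let $t_1\uparrow t_0$, $\varepsilon\downarrow0$ and $\kappa\downarrow0$, in this order. ∎

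## 3. Regularity in space

**Proposition 3.1.** *If $u$ is normalized, then $|u(x,t)-u(y,t)|\le C|x-y|^\gamma$ for $x,y\in\overline B_7$ and $t\in[1/4,1]$.*

*Proof.* For $r\in[0,1]$ let
$$\omega(r)=\begin{cases}r^\gamma&\text{if }\sigma<p-1,\\[1mm] 2r-r^{1+\beta},\quad\beta=\dfrac{p-\sigma}{4(d+1)},&\text{if }\sigma\ge p-1.\end{cases}$$
In the second case $\gamma=1$ and $\beta\le1/8$. In both cases
$$\omega\text{ is increasing and concave},\qquad\omega(r)\ge r,\qquad\omega(\vartheta r)\le2\vartheta^\gamma\omega(r)\quad(0\le\vartheta\le1).\tag{3.1}$$
For a large universal $\Lambda$, define
$$\Psi(y,t)=\Lambda t^{-1/(p-2)}+(64-|y|^2)^{-2}.$$
It suffices to show that, for every $\nu>0$,
$$u(x,t)-u(y,t)<\phi(x,y,t):=\Psi(y,t)\,\omega(|x-y|)+\nu\qquad(y\in B_8,\ |x-y|\le1,\ 0<t\le1).\tag{3.2}$$

**Step 1: the contact point.** Suppose that (3.2) fails. On the set where it fails, $|x-y|$ is bounded below by the uniform continuity of $u$, so $\Psi$ is bounded above. This set is therefore compact. Let $(X,Y,t_0)$ be a point of it with the least time. Then $u(x,t)-u(y,t)\le\phi(x,y,t)$ for $t\le t_0$, with equality at $(X,Y,t_0)$.

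We now omit $t_0$ from the notation. Let $a,b$ be as in Lemma 2.1, and put
$$h=X-Y,\quad r=|h|>0,\quad L=\Psi(Y),\quad\lambda=\frac{L\omega(r)}r,\quad D=u(X)-u(Y)=b(h).$$
Then
$$\lambda\ge L\ge\Lambda,\qquad D=\lambda r+\nu\le2,\qquad r\le2/L.\tag{3.3}$$
Since $64-|Y|^2\ge L^{-1/2}$, the ball $B_{cL^{-1/2}}(Y)$ lies in $B_8$ for a small universal $c$, and
$$\Psi\le4L,\qquad|\nabla\Psi|\le CL^{3/2},\qquad|D^2\Psi|\le CL^2\qquad\text{in }B_{cL^{-1/2}}(Y).\tag{3.4}$$

**Step 2: the stopping radius.** Let $\varepsilon\in(0,1/2)$ be a universal constant, to be fixed in Step 3. The constant $\Lambda$ is chosen after $\varepsilon$. Define
$$m(\varrho)=\max_{|z|\le\varrho}|b(z)|,\qquad\rho=\max\{\varrho\in[0,2]:m(\varrho)\ge\varepsilon\lambda\varrho\}.$$
We have $m\le2$ and $m(r/\varepsilon)\ge D\ge\lambda r$. Therefore
$$\frac r\varepsilon\le\rho\le\frac2{\varepsilon L}.\tag{3.5}$$
For large $\Lambda$ we have $\rho\le1/4$, and (3.4) holds on $\overline B_{2\rho}(Y)$. By maximality, $m(\rho)=\varepsilon\lambda\rho$ and $m(\varrho)<\varepsilon\lambda\varrho$ for $\varrho>\rho$. Also $D\le m(\rho)$. Writing $\langle z\rangle=\max\{|z|,\rho\}$, we obtain
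$$|b(z)|+D\le2\varepsilon\lambda\langle z\rangle\qquad(|z|\le2).\tag{3.6}$$

Split $k_0=k_1+k_2$, where
$$k_1(z)=(\langle z\rangle^{-d-\sigma}-1)_+,\qquad k_2(z)=(k(z)-\rho^{-d-\sigma})_+ .$$
Note that $k_1\ge\frac12\langle z\rangle^{-d-\sigma}$ on $\overline B_{1/2}$. Set
$$I_1=\int\big(J(a)-J(b)\big)k_1,\qquad I_2=\limsup_{\kappa\downarrow0}\int_{|z|>\kappa}\big(J(a)-J(b)\big)k_2,\qquad G=\int(|b|+D)^{p-2}k_1 .$$

**Step 3: $I_1$ is coercive.** Since $a(z)=b(z+h)-D$,
$$I_1=\int\big(J(b-D)-J(b)\big)k_1\,dz+\int J(b(z)-D)\big(k_1(z-h)-k_1(z)\big)dz .$$
The first integral is at most $-c_pDG$. Since $r\le\rho/2$,
$$|k_1(z-h)-k_1(z)|\le Cr\langle z\rangle^{-d-\sigma-1}\mathbf 1_{B_2}(z).$$
By (3.6), the part of the second integral over $B_{1/2}$ is at most $C\varepsilon\lambda rG\le C\varepsilon DG$, with $C$ independent of $\varepsilon$. Fix $\varepsilon$ so that $C\varepsilon\le c_p/2$. Then
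$$I_1\le-\frac{c_p}2DG+Cr\int_{B_2\setminus B_{1/2}}(|b|+D)^{p-1}dz.\tag{3.7}$$

To bound $G$ from below, choose $z_0\in\overline B_\rho$ with $|b(z_0)|=\varepsilon\lambda\rho$, and define $\vartheta$ by $8\vartheta^\gamma=\varepsilon/2$. Let $|z-z_0|\le\vartheta\rho$. The contact inequality, (3.1), (3.4) and $\omega(\rho)/\rho\le\omega(r)/r$ give
$$|b(z)-b(z_0)|\le4L\omega(\vartheta\rho)+\nu\le8\vartheta^\gamma\lambda\rho+D .$$
Hence $|b|+D\ge\varepsilon\lambda\rho/2$ on $B_{\vartheta\rho}(z_0)\subset B_{2\rho}$, and
$$G\ge c\,\lambda^{p-2}\rho^{p-2-\sigma}.\tag{3.8}$$

**Step 4: the estimate of $I_2$.** We claim that, for large $\Lambda$,
$$I_2\le\frac{c_p}4DG.\tag{3.9}$$
For $|z|\le\rho$, apply the contact inequality to the pairs $(X+z,Y)$, $(X,Y+z)$ and $(X+z,Y+z)$. Using concavity, (3.3) and (3.4), we get
$$\begin{aligned}a(z)&\le g_1(z):=L\omega(|h+z|)-L\omega(r)\le\lambda|z|,\\ -b(z)&\le g_2(z):=\Psi(Y+z)\,\omega(|h-z|)-L\omega(r)\le C\lambda|z|,\\ a(z)-b(z)&\le(\Psi(Y+z)-L)\,\omega(r)\le CL^{1/2}\lambda r|z|.\end{aligned}$$
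If $a(z)>b(z)$, the first two lines show that both numbers lie in $[-C\lambda|z|,C\lambda|z|]$. If $a(z)\le b(z)$, then $J(a(z))\le J(b(z))$. In either case,
$$J(a(z))-J(b(z))\le CL^{1/2}\lambda^{p-1}r\,|z|^{p-1}\qquad(|z|\le\rho).\tag{3.10}$$

*Case $\sigma<p-1$.* By (3.10), (3.8) and (3.5),
$$I_2\le CL^{1/2}\lambda^{p-1}r\rho^{p-1-\sigma}\le CL^{1/2}\rho\,DG\le CL^{-1/2}DG .$$
This proves (3.9).

*Case $\sigma\ge p-1$.* Now $L\le\lambda\le2L$, $\frac12\le\omega'\le2$ and $\omega''(r)=-\beta(1+\beta)r^{\beta-1}$. We use $J(a)-J(b)\le J(g_1)+J(g_2)$.

On $B_{r/2}$ we have $|\nabla g_i|\le CL$ and $|D^2g_i|\le CL/r$. Therefore
$$J(g_i(z))+J(g_i(-z))\le CL^{p-1}r^{-1}|z|^p\qquad(|z|<r/2).\tag{3.11}$$

Let $z^\perp$ be the component of $z$ orthogonal to $h$. For a small universal $c_0$, consider the symmetric cone
$$\mathcal C=\{z\in B_{r/2}:|z^\perp|\le c_0r^{\beta/2}|z|\}.$$
Let $z\in\mathcal C$ and $\xi=h+\tau z$ with $|\tau|\le1$. The component of $z$ orthogonal to $\xi$ has length $r|z^\perp|/|\xi|\le2|z^\perp|$. Hence, for small $c_0$,
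$$D^2[\omega(|\cdot|)](\xi)\,z\cdot z\le-cr^{\beta-1}|z|^2+Cr^{-1}|z^\perp|^2\le-\tfrac c2r^{\beta-1}|z|^2 .$$
The terms of $D^2g_2$ that contain a derivative of $\Psi$ are bounded by $C(L^{3/2}+L^2r)\le CLr^{-1/2}$. This is negligible compared with $Lr^{\beta-1}$, because $r\le2/\Lambda$ and $\beta\le1/8$. Moreover $\nabla g_i(0)=\pm L\omega'(r)h/r+O(L^{1/2})$. So, for $z\in\mathcal C$,
$$g_i(\pm z)\le\pm l_i-q,\qquad\text{where}\quad l_i=\nabla g_i(0)\cdot z,\quad|l_i|\ge cL|z|,\quad q=cLr^{\beta-1}|z|^2 .$$
It follows that
$$J(g_i(z))+J(g_i(-z))\le J(l_i-q)-J(l_i+q)\le-cL^{p-1}r^{\beta-1}|z|^p\qquad(z\in\mathcal C).\tag{3.12}$$

The cone has solid angle at least $cr^{\beta(d-1)/2}$. We have $k_2\le k$ everywhere and $k_2\ge k/2$ on $B_{r/2}$. Use (3.12) on $\mathcal C$, use (3.11) on $B_{r^{5/4}}\setminus\mathcal C$, and use (3.10) on the rest of $B_\rho$. For the last region, note that $L^{1/2}r\le Cr^{1/2}$ and, since $-1<p-1-\sigma\le0$,
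$$\int_{r^{5/4}<|z|<1}|z|^{p-1}k\,dz\le Cr^{p-1-\sigma}r^{-1/4}|\log r| .$$
Since $\beta(d+1)/2=(p-\sigma)/8$, the three regions give
$$I_2\le L^{p-1}r^{p-1-\sigma}\Big(-c\,r^{(p-\sigma)/8}+Cr^{(p-\sigma)/4}+Cr^{1/4}|\log r|\Big).$$
As $0<p-\sigma\le1$, this is negative for large $\Lambda$. So (3.9) holds in this case too.

**Step 5: conclusion.** We have $\partial_t\Psi\ge-\Lambda^{2-p}\Psi^{p-1}/(p-2)$. Since $u(X,t)>u(Y,t)$ for $t$ near $t_0$, inequality (2.4) applies. Lemma 2.1, (3.7) and (3.9) now give
$$-C\Lambda^{2-p}L^{p-2}\lambda r\le-\frac{c_p}4DG+Cr .$$
Since $D\ge\lambda r$, this implies $G\le C\Lambda^{2-p}L^{p-2}+C/L$.

On the other hand, (3.8) gives $G\ge cL^{p-2}$. If $\sigma\ge p-2$, this follows from $\lambda\ge L$ and $\rho\le1$. If $\sigma<p-2$, it follows from $\rho\ge r$ and
$$\lambda^{p-2}r^{p-2-\sigma}=L^{p-2}r^{\gamma(p-2)-\sigma}=L^{p-2}.$$
Thus $c\le C\Lambda^{2-p}+C\Lambda^{1-p}$, which is false for a large universal $\Lambda$. This proves (3.2). ∎

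## 4. Regularity in time

**Proposition 4.1.** *If $u$ is normalized, then $|u(x,t)-u(x,\tau)|\le C|t-\tau|$ for $x\in B_1$ and $t,\tau\in[1/2,1]$.*

If $\sigma<p-1$, then $\gamma(p-1)>\sigma$. By Proposition 3.1, the integral $\mathcal Au=\int J(u(x+z,t)-u(x,t))k_0\,dz$ converges absolutely and is universally bounded on $B_6\times[1/4,1]$. The claim then follows from (2.2) and (2.3).

For $\sigma\ge p-1$ we need a linear estimate. Its kernel may vanish on an arbitrary set.

**Lemma 4.2.** *Let $0<\alpha<2$ and $0<T\le1$. Let $K(x,y,t)$ be measurable and symmetric in $x,y$, with*
$$0\le K\le K_0|x-y|^{-d-\alpha}\mathbf 1_{\{|x-y|\le1\}}.$$
*Let $w,H\in C(\overline B_5\times[0,T])$ be Lipschitz in $x$, uniformly in $t$. Suppose that $\partial_tw=\mathcal L(w+H)$ weakly in $B_4\times(0,T)$, where $\langle\mathcal Lv,\varphi\rangle=-\frac12\iint K\,\delta v\,\delta\varphi\,dx\,dy$. Then*
$$\sup_{B_1\times[0,T]}|w|\le C(d,\alpha,K_0)\Big(\sup_{B_5}|w(\cdot,0)|+\sup_t\operatorname{Lip}H(\cdot,t)+\|w\|_{L^2(B_5\times(0,T))}\Big).$$

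*Proof.* In this proof constants depend on $d,\alpha,K_0$. By linearity we may assume that the bracket is at most $1$, and it suffices to bound $w$ from above.

Fix $\vartheta\in(0,1/2]$ with $\vartheta^{2-\alpha}\le1/8$. For $j\ge0$ put $\rho_j=\vartheta^j$ and $R_j=1+2^{2-j}$. Starting from $\ell_0=1$, define recursively
$$w_j=(w-\ell_j(t))_+,\qquad\ell_{j+1}(t)=\ell_j(t)+2^{-j}+K_0\rho_{j+1}^{-d-\alpha}\int_0^t\|w_j(\tau)\|_{L^1(B_{R_j})}d\tau .$$
Let $E_j=\int_0^T\!\int_{B_{R_j}}w_j^2\,dx\,dt$, so that $E_0\le1$.

Fix $j$ and write $v=w_{j+1}$. Choose $\eta\in C_c^\infty(B_{R_j-2^{-j}})$ with $0\le\eta\le1$, $\eta=1$ on $B_{R_{j+1}}$ and $|\nabla\eta|\le2^{j+1}$. Since $v(\cdot,0)=0$, the chain rule (2.5) in $W^{\alpha/2,2}$ gives
$$\frac12\int\eta^2v^2(x,t)\,dx=\int_0^t\Big(\langle\mathcal L(w+H),\eta^2v\rangle-\ell_{j+1}'\int\eta^2v\,dx\Big)d\tau.\tag{4.1}$$
We split the kernel at $|x-y|=\rho_{j+1}$.

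*Long range.* Suppose that $\eta(x)v(x)>0$ and $\rho_{i+1}<|x-y|\le\rho_i$ for some $0\le i\le j$. Then $|y|<1+3\cdot2^{-j}+2^{-i}\le R_i$. Also $w(x)>\ell_{j+1}\ge\ell_i+2^{-i}$ and $H(y)-H(x)\le2^{-i}$. Hence
$$(w+H)(y)-(w+H)(x)\le w(y)-\ell_i\le w_i(y).$$
Summing over $i$, we get
$$\int_{|x-y|>\rho_{j+1}}K\,\big[(w+H)(y)-(w+H)(x)\big]dy\le K_0\sum_{i=0}^j\rho_{i+1}^{-d-\alpha}\|w_i\|_{L^1(B_{R_i})}=\ell_{j+1}' .$$
So the long-range part of (4.1) is absorbed by the term containing $\ell'_{j+1}$.

*Short range.* Let $\bar v=\max\{v(x),v(y)\}$. Considering separately the cases where $v(x)$ or $v(y)$ vanishes, we have
$$\delta w\;\delta(\eta^2v)\ge\delta v\;\delta(\eta^2v)=(\delta(\eta v))^2-v(x)v(y)(\delta\eta)^2 .$$
Also $|\delta(\eta^2v)|\le|\delta(\eta v)|+\bar v|\delta\eta|$. By Young's inequality,
$$-\delta(w+H)\,\delta(\eta^2v)\le2\bar v^2(\delta\eta)^2+(\delta H)^2\mathbf 1_{\{\bar v>0\}}\le C4^j|x-y|^2\big(w_j(x)^2+w_j(y)^2\big).$$
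The last step uses $v\le w_j$ and $\mathbf 1_{\{v>0\}}\le4^jw_j^2$. If $|x-y|\le\rho_{j+1}$, the left side vanishes unless both points lie in $B_{R_j}$. Since $T\le1$, (4.1) gives
$$E_{j+1}\le\sup_t\int\eta^2v^2dx\le C4^j\rho_{j+1}^{2-\alpha}E_j\le C2^{-j}E_j .$$

Thus $E_j\le C^j2^{-j(j-1)/2}$, which decays faster than any geometric sequence. Consequently, for all $j$ and $t$,
$$\ell_j(t)\le3+C\sum_{i\ge0}\vartheta^{-(i+1)(d+\alpha)}E_i^{1/2}\le C_*,$$
where $C_*=C_*(d,\alpha,K_0)$. Finally, $\int_0^T\!\int_{B_1}(w-C_*)_+^2\le E_j\to0$, so $w\le C_*$ on $B_1\times[0,T]$. ∎

*Proof of Proposition 4.1 for $\sigma\ge p-1$.* Translate time so that $[1/4,1]$ becomes $[0,T]$, with $T=3/4$. By Proposition 3.1 and (2.3), both $u$ and $f$ are Lipschitz in $x$ on $\overline B_7\times[0,T]$, with universal constants.

**Step 1: $\|\partial_tu\|_{L^2(B_5\times(0,T))}\le C$.** Take $\eta\in C_c^\infty(B_6)$ with $0\le\eta\le1$ and $\eta=1$ on $B_5$. Put
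$$e(t)=\frac1{2p}\iint|\delta u(t)|^p\,\eta(x)\eta(y)\,k_0(x-y)\,dx\,dy .$$
Then $0\le e\le C$. Fix $t$ and let $v=u(\cdot,t+\tau)-u(\cdot,t)$. We have the identity
$$\delta(\eta^2v)=\eta(x)\eta(y)\,\delta v+\delta\eta\,\big((\eta v)(x)+(\eta v)(y)\big).$$
For the first term use $J(A)(A-B)\ge(|A|^p-|B|^p)/p$. For the second use $|J(\delta u)\,\delta\eta|\le C|x-y|^p$ and $\int|z|^pk_0\,dz<\infty$. This gives
$$\langle\mathcal Au(t+\tau)+f(t+\tau),\eta^2v\rangle\le e(t)-e(t+\tau)+C\|\eta v\|_{L^2}.$$

Let $Z(h)=\int_0^{T-h}\|\eta\,(u(t+h)-u(t))\|_{L^2}^2\,dt$. Integrate the last inequality over $\tau\in(0,h)$ using the chain rule, and then over $t\in(0,T-h)$. Since $\int_0^{T-h}(e(t)-e(t+\tau))\,dt\le C\tau$, we obtain
$$Z(h)\le Ch^2+C\int_0^hZ(\tau)^{1/2}d\tau .$$
So $Z^*(h)=\sup_{\tau\le h}Z(\tau)$ satisfies $Z^*\le Ch^2+Ch\sqrt{Z^*}$. Hence $Z(h)\le Ch^2$, which proves Step 1.

**Step 2: comparison with a rescaled solution.** Let $1<\mu\le2$ and $\Phi(x,t)=\int_0^tf(x,\tau)\,d\tau$. For $0\le t\le T/\mu$ define
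$$u_\mu(x,t)=\mu^{\frac1{p-2}}u(x,\mu t),\qquad H(x,t)=\mu^{\frac1{p-2}}\Phi(x,\mu t)-\Phi(x,t),\qquad w=u_\mu-u-H .$$
Since $\mathcal A$ is homogeneous of degree $p-1$, equation (2.2) gives
$$\partial_tw=\mathcal Au_\mu-\mathcal Au=\mathcal L(u_\mu-u)=\mathcal L(w+H)\qquad\text{in }B_4\times(0,T/\mu).$$
Here $\mathcal L$ has the symmetric kernel
$$K(x,y,t)=k_0(x-y)\int_0^1J'\big(\theta\,\delta u_\mu+(1-\theta)\,\delta u\big)d\theta\qquad(x,y\in B_5).$$
By the spatial Lipschitz bound, $0\le K\le C|x-y|^{-d-\alpha}\mathbf 1_{\{|x-y|\le1\}}$ with $\alpha=\sigma-p+2\in[1,2)$.

Write
$$H=(\mu^{1/(p-2)}-1)\,\Phi(x,\mu t)+\int_t^{\mu t}f(x,\tau)\,d\tau .$$
This shows that $|H|+\operatorname{Lip}H(\cdot,t)\le C(\mu-1)$ on $\overline B_5$. No time regularity of $f$ is used here. Also $|w(\cdot,0)|\le C(\mu-1)$.

Next, $u(x,\mu t)-u(x,t)=\int_1^\mu t\,(\partial_tu)(x,\theta t)\,d\theta$. Step 1 and Minkowski's inequality therefore give $\|w\|_{L^2(B_5\times(0,T/\mu))}\le C(\mu-1)$.

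Lemma 4.2 now yields $|w|\le C(\mu-1)$ on $B_1\times[0,T/\mu]$. Hence $|u(x,\mu t)-u(x,t)|\le C(\mu-1)$ there. With $\mu=\tau/t$, this reads
$$|u(x,\tau)-u(x,t)|\le C\,\frac{\tau-t}t\qquad\big(x\in B_1,\ 0<t<\tau\le\min\{2t,T\}\big).$$
This is a Lipschitz bound on $[1/4,T]$, which is $[1/2,1]$ in the original time variable. ∎

## 5. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Fix $(x_0,t_0)\in B_R\times(-T,0)$. Let $\varrho=R/13$, let $M_1=C_1M$ with $C_1\ge1$, and let $\theta=\varrho^\sigma M_1^{2-p}$. The last term in $M$ ensures that $\theta\le T$. So
$$\tilde u(x,t)=M_1^{-1}u\big(x_0+\varrho x,\ t_0+\theta(t-1)\big)$$
solves (1.1) near $\overline B_{12}\times[0,1]$, and $|\tilde u|\le1$ there. Splitting the integral into the parts corresponding to $B_{2R}$ and to its complement gives
$$\int|\tilde u(y,t)|^{p-1}(1+|y|)^{-d-\sigma}dy\le C(M/M_1)^{p-1}\qquad\text{for a.e. }t\in(0,1).$$
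Thus $\tilde u$ is normalized for a large universal $C_1$.

Proposition 3.1 gives $|u(x,t_0)-u(x_0,t_0)|\le CM(|x-x_0|/R)^\gamma$ for $|x-x_0|\le\varrho$. For the other $x\in B_R$ the same bound follows from $|u|\le M$. Proposition 4.1 shows that $u(x_0,\cdot)$ is Lipschitz on $[t_0-\theta/2,t_0]$ with constant $CM^{p-1}R^{-\sigma}$. Since $(x_0,t_0)$ is arbitrary and $\theta$ does not depend on it, the theorem follows. ∎

*Proof of Theorem 2.* The idea is that, just above the exponent $\gamma$, equation (1.1) is an ordinary differential equation in a Banach space and has no smoothing effect.

Choose $\gamma_j\in(\gamma,1)$ with $\gamma_j\downarrow\gamma$. Since $\gamma_j(p-2)>\sigma$, there are $c_j\in(0,1]$ with
$$\sum_jc_j^{p-2}\int\min\{|z|,1\}^{\gamma_j(p-2)}k(z)\,dz<\infty .$$
Let $\omega(r)=\sup_jc_j\min\{r,1\}^{\gamma_j}$. This function is nondecreasing and subadditive. It satisfies $\omega(r)\le\min\{r,1\}^\gamma$ and $\int\omega(|z|)^{p-2}k\,dz<\infty$. Define
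$$\|v\|_\omega=\|v\|_\infty+\sup_{x\ne y}\frac{|v(x)-v(y)|}{\omega(|x-y|)},\qquad Av(x)=\int J(v(x+z)-v(x))\,k(z)\,dz .$$
If $\|v\|_\omega,\|\tilde v\|_\omega\le3$, the integrals converge absolutely, and (2.1) gives
$$\|Av-A\tilde v\|_\infty\le C_2\|v-\tilde v\|_\infty$$
for some constant $C_2$. Taking $\tilde v=0$ and $\tilde v=v(\cdot+h)$ shows that $\|Av\|_\omega\le C_2\|v\|_\omega\le3C_2$.

Let $u_0(x)=\omega(|x|)$, so that $\|u_0\|_\omega\le2$, and let $T=1/(6C_2)$. The set
$$\{u\in C([-T,T];C_b(\mathbb R^d)):\|u(t)\|_\omega\le3\text{ for all }t\}$$
is complete in the supremum metric. The map $u\mapsto u_0+\int_0^tAu(\tau)\,d\tau$ is a contraction of this set into itself.

The fixed point $u$ solves (1.1) pointwise. Since $\omega\le1$, both $\int\omega(|z|)^{p}k\,dz$ and $\int\omega(|z|)^{p-1}k\,dz$ are finite. So $u\in L^\infty(-T,T;W^{s,p}_{\rm loc})$, and $u$ is a weak solution by Fubini's theorem.

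Finally, $\|u(t)-u_0\|_\omega\le3C_2T=1/2$. Hence, for $|x|\le1$, all $t$ and all $j$,
$$u(x,t)-u(0,t)\ge\tfrac12\,\omega(|x|)\ge\tfrac12c_j|x|^{\gamma_j}.$$
Given $\gamma'>\gamma$, choose $j$ with $\gamma_j<\gamma'$ to conclude. ∎

## 6. Proof of Theorem 3

A stationary weak solution is a time-independent weak solution of (1.1). For $\sigma\ge p-2$, part (a) therefore follows from Theorem 1 by letting $T\to\infty$. From now on let $\sigma<p-2$. By scaling we may assume that $u$ is normalized. We may also assume that $u$ is not a.e. constant in $\mathbb R^d$.

**Part (a).** Take $\omega(r)=r$, which satisfies (3.1), and $\Psi(y)=\Lambda+(64-|y|^2)^{-2}$. Suppose that
$$\nu:=\sup\{u(x)-u(y)-\Psi(y)|x-y|:\ y\in B_8,\ |x-y|\le1\}>0 .$$
By the compactness argument in Step 1 of Proposition 3.1, the supremum is attained at some $(X,Y)$. We keep the notation of that proof. Steps 2 and 3 and the first case of Step 4 use only the properties (3.1) of $\omega$. So (3.7) and (3.9) hold once $\Lambda$ exceeds a universal constant. Apply Lemma 2.1 with $\partial_t\phi=0$ and drop the negative term $-c_pDG/4$. This gives
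$$0\le Cr\int_{B_2\setminus B_{1/2}}(|b|+D)^{p-1}dz+f(X)-f(Y).$$

We have $f(Y)=\int J(b)k_\infty\,dz$ and $f(X)=\int J(b(z)-D)k_\infty(z-h)\,dz$. Also $|k_\infty(z-h)-k_\infty(z)|\le Crk_\infty(z)$. By (2.1),
$$f(X)-f(Y)\le-c_pD\int(|b|+D)^{p-2}k_\infty\,dz+Cr\int(|b|+D)^{p-1}k_\infty\,dz .$$
Since $D\ge\Lambda r$, we conclude that
$$\Lambda\int_{\mathbb R^d}(|b|+D)^{p-2}k_\infty\,dz\le C\int_{\mathbb R^d}(|b|+D)^{p-1}k_\infty\,dz.\tag{6.1}$$

If $|u|\le1$ in $\mathbb R^d$, then $0<|b|+D\le4$. So (6.1) is impossible for a large universal $\Lambda$.

In general, the right side of (6.1) is universally bounded, and the left side is at least $c\Lambda m_0$, where
$$m_0=\min_{|\xi|\le1}\int|u(y)-\xi|^{p-2}(1+|y|)^{-d-\sigma}dy>0 .$$
So (6.1) is impossible when $\Lambda>C/m_0$.

In both cases $\nu\le0$ for a suitable $\Lambda$, and $u$ is Lipschitz in $B_7$. In the first case the constant is universal, and scaling gives the stated estimate.

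**Part (b).** Fix $0<\alpha<\min\{1,p-2-\sigma\}$. Constants may now depend on $u$ and $\alpha$. We use the inequality
$$|J'(A)-J'(B)|\le C(|A|+|B|)^{p-2-\alpha}|A-B|^\alpha.\tag{6.2}$$
Let $\chi\in C_c^\infty(B_1)$ be even, with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. By (6.2) and the tail bound, the function
$$\tilde F(x,a)=\int J(u(y)-a)\,((1-\chi)k)(x-y)\,dy$$
is $C^{1,\alpha}$ on bounded sets. Since $u$ is Lipschitz in $B_7$ and $\sigma<p-1$, the equation holds pointwise:
$$\int J(u(x+z)-u(x))\,(\chi k)(z)\,dz+\tilde F(x,u(x))=0\qquad(x\in B_5).$$

The difference quotients in $x$ of the integrand are bounded by $C|z|^{p-2}(\chi k)(z)$. This is integrable because $\sigma<p-2$. So we may differentiate at every point $x\in B_4$ where $u$ is differentiable, and we obtain
$$S(x)\nabla u(x)=\int N(x,y)\nabla u(y)\,dy+(\nabla_x\tilde F)(x,u(x)).\tag{6.3}$$
Here
$$N(x,y)=J'(u(y)-u(x))\,(\chi k)(y-x),$$
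$$S(x)=\int N(x,y)\,dy-\partial_a\tilde F(x,u(x))=(p-1)\int|u(y)-u(x)|^{p-2}k(x-y)\,dy .$$
Since $u$ is not constant, $S>0$ everywhere in $B_4$.

Let $x,x'\in B_4$ with $r=|x-x'|\le1/2$. The integrals of $N(x,\cdot)$ and $N(x',\cdot)$ over $B_{2r}(x)$ are at most $Cr^{p-2-\sigma}$. Outside this ball, (6.2) gives
$$|N(x,y)-N(x',y)|\le Cr^\alpha|x-y|^{p-2-\sigma-\alpha-d}\,\mathbf 1_{\{|x-y|\le2\}} .$$
Hence $\|N(x,\cdot)-N(x',\cdot)\|_{L^1}\le Cr^\alpha$. Since $\nabla u$ is bounded in $B_7$, both $S$ and the right side of (6.3) belong to $C^{0,\alpha}(B_4)$. Dividing by $S$ shows that $\nabla u$ agrees a.e. with a function in $C^{0,\alpha}_{\rm loc}(B_4)$. Thus $u\in C^{1,\alpha}_{\rm loc}(B_4)$. ∎
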